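\documentclass[a4paper,11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcounter{seg}[section]
\renewcommand{\theseg}{\thesection.\arabic{seg}}
\newcommand{\seg}{\par\bigskip\refstepcounter{seg}\noindent\textbf{(\theseg)}\ }
\newenvironment{claim}[1]{\textbf{#1.}\ \itshape}{\par}
\numberwithin{equation}{seg}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\Sym}{\mathfrak{S}}
\newcommand{\Alt}{{\textstyle\bigwedge}}
\newcommand{\Vhat}{\hat V}
\newcommand{\Dhat}{\hat D}
\newcommand{\Lt}{\tilde L}
\newcommand{\crys}{\mathrm{crys}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title{The $F$-crystals of smooth projective varieties in odd degree}
\author{Claude}
\date{Autonomous unpublished manuscript}
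\maketitle

\noindent{\scshape Abstract.}
Let $n$ be odd. We determine, up to isomorphism, all $F$-crystals which occur as the $n$-th crystalline cohomology modulo torsion of a smooth projective variety over an algebraically closed field of characteristic $p$. They are exactly those for which $F$ divides $p^n$ and whose Newton polygon is symmetric. This solves the integral form of Manin's problem in every odd degree.

\section*{Introduction}

Let $k$ be an algebraically closed field of characteristic $p>0$ and let $W$ be its ring of Witt vectors. For a smooth projective variety $X$ over $k$ we set
\[
H^n(X)=H^n_{\crys}(X/W)/\text{torsion}.
\]
This is an $F$-crystal. Two restrictions on $M=H^n(X)$ are classical:
\begin{enumerate}
\item[(a)] $M$ is \emph{of level $n$}, that is, $p^nM\subset FM\subset M$.
\item[(b)] $M$ is \emph{$n$-symmetric}, that is, the Newton slopes $\lambda$ and $n-\lambda$ have the same multiplicity for every $\lambda$.
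\end{enumerate}

For $n=1$ there are no others. This is Manin's conjecture \cite{Man}, proved by Honda and Serre (see \cite{Ta}) and by a different method by Oort \cite{Oo}. The conjecture is a statement up to isogeny. In degree one this makes no difference, because every lattice of level one in the cohomology of an abelian variety belongs to an isogenous abelian variety.

In higher degree there is no such theory of isogenies. An isogeny class contains in general a positive-dimensional family of non-isomorphic crystals of level $n$, and one may ask which of them come from geometry. We do not know of a published answer for any $n\ge2$. We prove:

\medskip\noindent
\begin{claim}{Theorem}
Let $n\ge3$ be odd. An $F$-crystal $M$ over $k$ is isomorphic to $H^n(X)$ for some smooth projective variety $X$ over $k$ if and only if it is of level $n$ and $n$-symmetric. In this case $X$ can be chosen of dimension $n+1$ and with $H^i(X)=0$ for all odd $i<n$.
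\end{claim}
\medskip

There is no condition on $p$ or on $k$, and no summand has to be added to $M$. The situation is thus quite different from that over the complex numbers, where Griffiths transversality prevents most Hodge structures of higher weight from being geometric.

Mazur's inequality \cite{Maz} says that the Newton polygon of an $F$-crystal lies on or above its Hodge polygon. Kottwitz and Rapoport \cite{KR} proved the converse for abstract crystals. The theorem makes their result geometric:

\medskip\noindent
\begin{claim}{Corollary}
Let $n\ge 3$ be odd. Let an $n$-symmetric Newton polygon be given, and a convex polygon with integral slopes in $[0,n]$ and integral vertices which lies on or below it and has the same end points. Then these are the Newton and the Hodge polygon of the crystal $H^n(X)$ for some smooth projective $X$.
\end{claim}
\medskip

We do not treat even degrees. We also do not control the torsion in the cohomology of $X$, so the Hodge polygon in the corollary need not be the one given by the Hodge numbers of $X$.

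Our varieties are obtained by the Godeaux--Serre construction \cite{Se} from a finite group acting on an abelian variety. Invariants of finite groups in the cohomology of products have been used to prescribe Hodge numbers by Schreieder \cite{Sch}, and to violate Hodge symmetry by Petrov \cite{Pe}. See also van Dobben de Bruyn and Paulsen \cite{DP} for Hodge numbers modulo an integer in characteristic $p$. To prescribe a lattice instead of numerical invariants we need two further results, \eqref{lattice} and \eqref{rigid}. They form the main part of the proof.

Section 1 collects facts on crystals and abelian varieties. In section 2 we show that every lattice of level $n$ is cut out by the $n$-th tensor power of a Dieudonn\'e module. In section 3 we realize the isogeny class of $M$ by the invariants of a finite group. This group does not preserve the Dieudonn\'e module of section 2, and in section 4 we replace it by a larger group which acts integrally and has the same lattice of invariants. The variety is constructed in section 5.

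\smallskip
\noindent{\itshape Notation}. Throughout, $n\ge3$ is odd and $K=W[1/p]$. For a $K$-vector space $V$ we identify $\Alt^nV$ with the space of antisymmetric tensors in $V^{\otimes n}$. We write $\Sym_t$ for the symmetric group and $G\wr\Sym_t=G^t\rtimes\Sym_t$.

\section{Preliminaries on crystals and abelian varieties}

\seg\label{iso}
An \emph{isocrystal} is a finite-dimensional $K$-vector space $N$ with a bijective Frobenius-linear map $F$. We denote by $N_\lambda$ its part of slope $\lambda$. By the theorem of Dieudonn\'e and Manin the category of isocrystals is semisimple. It has one simple object $I_\lambda$ for each $\lambda\in\QQ$, and the dimension of $I_\lambda$ is the denominator of $\lambda$. We use the following consequences (see \cite{Ka}).
\begin{enumerate}
\item If $U$ and $U'$ are isoclinic of the same slope, then
\[
\Hom(U,U')\otimes_{\QQ_p}K=\Hom_K(U,U').
\]
\item If $M\subset N$ is a $W$-lattice and $x\in N_\lambda$, there is an integer $c$ such that $F^ix\in p^{\lfloor\lambda i\rfloor-c}M$ for all $i\in\ZZ$.
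\item An isocrystal with slopes in $[0,1]$ contains a lattice of level one.
\end{enumerate}
Crystals and lattices of level one are called \emph{Dieudonn\'e modules} and \emph{Dieudonn\'e lattices}.

\seg\label{dual}
Let $M$ be a crystal of level $n$. Its slopes lie in $[0,n]$. The Fitting decompositions for $F$ and for $p^nF^{-1}$ show that the components of slope $0$ and of slope $n$ of an element of $M$ are again in $M$.

We denote by $M^*$ the module $\Hom_W(M,W)$ endowed with $p^n$ times the dual Frobenius. It is of level $n$, and its slopes are the numbers $n-\lambda$, where $\lambda$ is a slope of $M$. For a Dieudonn\'e module $D$ we define $D^*$ in the same way, with $p$ in place of $p^n$. Then $(D_1\otimes\dots\otimes D_n)^*=D_1^*\otimes\dots\otimes D_n^*$.

\seg\label{necessary}
We recall why $H^n(X)$ has the properties (a) and (b) for smooth projective $X$. Property (a) follows from the description of Frobenius as an isomorphism onto $L\eta_p$ of the crystalline complex (\cite{BO}, \S8). Over a finite field, (b) follows from Poincar\'e duality and the hard Lefschetz theorem \cite{KM}. The general case is reduced to this one by specialization; see also \cite{Su}.

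\seg\label{abrep}
For an abelian variety $B$ over $k$ the crystalline cohomology is the exterior algebra on $H^1(B)$, which is the contravariant Dieudonn\'e module of $B[p^\infty]$ (\cite{Il}, II.7.1).

Let $\Delta$ be a finite group. A \emph{geometric representation} of $\Delta$ is an isocrystal $V=H^1(B)[1/p]$ on which $\Delta$ acts by maps induced by elements of $\End(B)\otimes\QQ$. Its slopes lie in $[0,1]$.

\medskip\noindent
\begin{claim}{Lemma}
Let $D$ be a $\Delta$-stable Dieudonn\'e lattice in a geometric representation $V$. Then there is an abelian variety $B'$, on which $\Delta$ acts by group automorphisms, with an equivariant isomorphism $H^1(B')\cong D$.
\end{claim}

\begin{proof}
Let $\varphi_\delta\in\End(B)\otimes\QQ$ induce $\delta\in\Delta$, and choose $m>0$ such that all $m\varphi_\delta$ are endomorphisms. The image $B_0$ of $(m\varphi_\delta)_\delta\colon B\to B^\Delta$ is isogenous to $B$. The quasi-isogenies $\varphi_\delta$ act on $B_0$ by permutations of the coordinates, hence by automorphisms. After multiplying $D$ by a power of $p$ we have $D\subset H^1(B_0)$. By Dieudonn\'e theory this inclusion belongs to an isogeny $B_0\to B'$ with $\Delta$-stable kernel.
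\end{proof}

\section{Crystals and tensor products of Dieudonn\'e modules}

\seg\label{generate}
\begin{claim}{Lemma}
Let $M$ be a crystal of level $n$ and let $x\in M$. There are Dieudonn\'e modules $D_1,\dots,D_n$ and a morphism of crystals
\[
\beta\colon D_1\otimes\dots\otimes D_n\to M
\]
with the following properties.
\begin{enumerate}
\item The image of $\beta$ contains $x$.
\item Every slope of a $D_j$ has the form $\lambda/n$ for a slope $\lambda$ of $M$.
\item The map $\beta[1/p]$ vanishes on $\bigotimes_jD_j[1/p]_{\mu_j}$ unless $\mu_1=\dots=\mu_n$.
\end{enumerate}
\end{claim}

\begin{proof}
Set $N=M[1/p]$ and write $x=\sum x_\lambda$ with $x_\lambda\in N_\lambda$. Fix a constant $c$ as in \eqref{iso}~(2) which works for all $x_\lambda$. Let $m>0$ be an integer such that $m\lambda/n\in\ZZ$ for all slopes $\lambda$ of $N$, and such that
\begin{equation}\label{mlarge}
\frac m2\,\min\Bigl(\frac\lambda n,\,1-\frac\lambda n\Bigr)\ge c+1
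\end{equation}
for all slopes $\lambda\ne0,n$.

Let $R^\lambda$ be the isocrystal with basis $r_\lambda,Fr_\lambda,\dots,F^{m-1}r_\lambda$ and with $F^mr_\lambda=p^{m\lambda/n}r_\lambda$. Let $P^\lambda$ be the isocrystal $\Hom_K((R^\lambda)^{\otimes(n-1)},N_\lambda)$. Both are isoclinic of slope $\lambda/n$. Let $y_\lambda\in P^\lambda$ send $r_\lambda^{\otimes(n-1)}$ to $x_\lambda$ and all other tensor products of basis vectors to zero. For $i_1,\dots,i_n\in\ZZ$ we then have
\[
(F^{i_1}y_\lambda)(F^{i_2}r_\lambda\otimes\dots\otimes F^{i_n}r_\lambda)
=p^{(\lambda/n)\sum_j(i_j-i_1)}F^{i_1}x_\lambda
\]
if all $i_j$ are congruent modulo $m$. Otherwise the left hand side is zero.

Set $y=\sum y_\lambda$, $r=\sum r_\lambda$ and $i^-=\max(0,-i)$. We define
\[
D_1=\sum_{i\in\ZZ}Wp^{i^-}F^iy\subset\bigoplus_\lambda P^\lambda,\qquad
D_2=\dots=D_n=\sum_{i\in\ZZ}Wp^{i^-}F^ir\subset\bigoplus_\lambda R^\lambda .
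\]
These modules are stable under $F$ and $pF^{-1}$. They are finitely generated by \eqref{iso}~(2), since $i^-+\mu i\ge0$ for $0\le\mu\le1$. Hence they are Dieudonn\'e modules, and (2) holds. Let $\beta$ be the sum over $\lambda$ of the maps which project every factor to its $\lambda$-component and then evaluate. It commutes with $F$, it satisfies (3), and $\beta(y\otimes r\otimes\dots\otimes r)=x$.

It remains to show that $\beta$ takes values in $M$. Consider the tensor product of the generators with indices $i_1,\dots,i_n$. We may assume that the indices are congruent modulo $m$. The image is then $\sum z_\lambda$ with
\[
z_\lambda=p^{e_\lambda-\lambda i_1}F^{i_1}x_\lambda,\qquad
e_\lambda=\sum_j\Bigl(i_j^-+\frac\lambda n\,i_j\Bigr).
\]
If all $i_j$ are equal to $i$, this sum is $F^ix$ for $i\ge0$ and $(p^nF^{-1})^{-i}x$ for $i<0$. So it lies in $M$.

Otherwise $|i_j|\ge m/2$ for some $j$. All terms of $e_\lambda$ are nonnegative. For $\lambda\neq0,n$ we get $e_\lambda\ge c+1$ from \eqref{mlarge}, and hence $z_\lambda\in M$. For $\lambda\in\{0,n\}$ we have $x_\lambda\in M$ by \eqref{dual}, and $p^{-\lambda}F$ is bijective on $M\cap N_\lambda$. So $z_\lambda\in M$ in this case too.
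\end{proof}

\seg\label{lattice}
For an isocrystal $V$ let $\iota_1,\dots,\iota_t\colon V\to V^t$ be the inclusions, and set
\[
\diag=\sum_{i=1}^t\iota_i^{\otimes n}\colon V^{\otimes n}\to(V^t)^{\otimes n}.
\]

\noindent
\begin{claim}{Proposition}
Let $V$ be an isocrystal with slopes in $[0,1]$, let $N$ be a subisocrystal of $\bigoplus_\mu\Alt^nV_\mu$, and let $M\subset N$ be a lattice of level $n$. Then there are $t\ge1$ and a Dieudonn\'e lattice $D\subset V^t$ such that
\[
M=\{\,x\in N\mid\diag(x)\in D^{\otimes n}\,\}.
\]
\end{claim}

\begin{proof}
We apply \eqref{generate} to the members of a basis of $M^*$. The sum of the resulting maps $\beta$ is surjective. Its dual is a morphism of crystals
\[
M\to\bigoplus_\nu D_{\nu,1}\otimes\dots\otimes D_{\nu,n}
\]
with Dieudonn\'e modules $D_{\nu,j}$, and it is split injective over $W$. Set $D'=\bigoplus_{\nu,j}D_{\nu,j}$ and $V'=D'[1/p]$. Antisymmetrization maps the target isomorphically onto a direct summand of the $W$-module $D'^{\otimes n}$; a retraction is the projection to the components in the given order. Using \eqref{generate}~(3) we obtain a morphism
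\[
\varphi\colon N\to\bigoplus_\mu\Alt^nV'_\mu\qquad\text{with}\qquad\varphi^{-1}(D'^{\otimes n})=M.
\]
The slopes of $V'$ have the form $\lambda/n$ for slopes $\lambda$ of $N$. They are therefore slopes of $V$.

We claim that $\varphi$ is the restriction of $\sum_{i=1}^te_i^{\otimes n}$ for suitable morphisms $e_i\colon V\to V'$. By semisimplicity $\varphi$ extends to a sum of morphisms $\Alt^nV_\mu\to\Alt^nV'_\mu$. Composing with the projector onto the antisymmetric tensors we get $\Sym_n$-equivariant morphisms $V_\mu^{\otimes n}\to V_\mu'^{\otimes n}$. By \eqref{iso}~(1) these are symmetric tensors in $\Hom(V_\mu,V'_\mu)^{\otimes n}$, hence $\QQ_p$-linear combinations of tensors $e^{\otimes n}$. Every element of $\QQ_p$ is a sum of $n$-th powers: as $n$ is odd, these sums form an additive subgroup, which is open and stable under multiplication by $p^{-n}$. So the coefficients can be absorbed. We extend each $e$ by zero on the other slope parts of $V$, and the claim follows.

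Adding a pair $e,-e$ to the $e_i$ does not change $\sum e_i^{\otimes n}$. Since all slopes of $V'$ occur in $V$, we may therefore assume that $\rho=(e_1,\dots,e_t)\colon V^t\to V'$ is surjective. On $N$ we have $\rho^{\otimes n}\circ\diag=\varphi$.

Choose a splitting $V^t=V'\oplus\ker\rho$ of isocrystals and a Dieudonn\'e lattice $D''\subset\ker\rho$. Set $D=D'\oplus p^{-m}D''$. If $x\in N$ and $\diag(x)\in D^{\otimes n}$, then $\varphi(x)\in D'^{\otimes n}$ and so $x\in M$. Conversely let $x\in M$. The component of $\diag(x)$ in $V'^{\otimes n}$ is $\varphi(x)\in D'^{\otimes n}$. Every other component has a tensor factor in $\ker\rho$, so it lies in $D^{\otimes n}$ for large $m$. As $M$ is finitely generated, one $m$ works for all $x\in M$.
\end{proof}

\section{Realization of the isogeny class}

\seg\label{admissible}
A geometric representation $V$ of a finite group $\Delta$ is called \emph{admissible} if
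\[
(V^{\otimes i})^\Delta=0\qquad\text{for all odd } i<n.
\]
Let $V_1$ and $V_2$ be admissible representations of $\Delta_1$ and $\Delta_2$. Consider a tensor product of copies of $V_1$ and $V_2$ of odd length at most $n$. Unless it is $V_1^{\otimes n}$ or $V_2^{\otimes n}$, one of the $V_j$ occurs an odd number of times less than $n$. Hence $V_1\oplus V_2$ is an admissible representation of $\Delta_1\times\Delta_2$, and
\[
\bigl(\Alt^n(V_1\oplus V_2)\bigr)^{\Delta_1\times\Delta_2}=(\Alt^nV_1)^{\Delta_1}\oplus(\Alt^nV_2)^{\Delta_2}.
\]
It follows that for admissible $V$ the representation $V^t$ of $\Delta\wr\Sym_t$ is admissible, and that
\begin{equation}\label{wreath}
\bigl(\Alt^n(V^t)\bigr)^{\Delta\wr\Sym_t}=\diag\bigl((\Alt^nV)^\Delta\bigr).
\end{equation}

\seg\label{rational}
\begin{claim}{Proposition}
Let $N$ be an $n$-symmetric isocrystal with slopes in $[0,n]$. There is an admissible representation $V$ of a finite group $\Delta$ such that $(\Alt^nV)^\Delta$ is isomorphic to $N$ and is contained in $\bigoplus_\mu\Alt^nV_\mu$.
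\end{claim}

\medskip
By \eqref{admissible} it suffices to treat $N=I_\lambda\oplus I_{n-\lambda}$ with $0\le\lambda<n/2$, and $N=I_{n/2}$. We first write $N$ as an exterior power over a CM field, as in Weil's construction \cite{We}.

\seg\label{cm}
\begin{claim}{Lemma}
For such an $N$ there are an abelian number field $L$, an \'etale $L$-algebra $L'$ of degree $n$ which is split by a cyclotomic field, and an abelian variety $A$ over $k$ with $L'\subset\End(A)\otimes\QQ$, such that $U=H^1(A)[1/p]$ has the following properties.
\begin{enumerate}
\item $U$ is free of rank one over $L'\otimes_\QQ K$.
\item The slope parts of $U$ are cut out by idempotents of $L\otimes\QQ_p$.
\item The exterior power $\Alt^n_LU$, formed over $L\otimes_\QQ K$, is isomorphic to $N$.
\end{enumerate}
\end{claim}

\begin{proof}
For $N=I_{n/2}$ let $A=A_0^n$ with a supersingular elliptic curve $A_0$. Let $L$ be an imaginary quadratic subfield of $\End(A_0)\otimes\QQ$ and let $L'=L^n$. Then $\Alt^n_LU$ has dimension $2$ and slope $n/2$.

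Now let $\lambda=a/b<n/2$ be in lowest terms. There is a totally real cyclic field $L_0'$ of degree $nb$ with only one prime above $p$ (existence of cyclic extensions with given local degrees, \cite{AT}, Ch.~X, Thm.~5). Let $L_0$ be its subfield of degree $b$. Let $E$ be an imaginary quadratic field in which $p=\mathfrak p\bar{\mathfrak p}$ splits. We set $L=EL_0$ and $L'=EL_0'$.

Fix an embedding $\bar\QQ\to\bar\QQ_p$. Choose a CM type of $L'$ which contains exactly $a$ of the $nb$ embeddings inducing $\mathfrak p$. An abelian variety of this type has good reduction over some number field. Let $A$ be the base change to $k$ of its reduction. Then (1) holds, because $[L':\QQ]=2\dim A$. By the formula of Shimura and Taniyama (\cite{Ta}, Lemme~5), the $\mathfrak p$-part of $U$ is isoclinic of slope $a/nb$ and the $\bar{\mathfrak p}$-part is isoclinic of slope $1-a/nb$. This gives (2). The two corresponding parts of $\Alt_L^nU$ have dimension $b$ and slopes $\lambda$ and $n-\lambda$, which gives (3).
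\end{proof}

\seg
{\it Proof of \eqref{rational}}.
Choose an even integer $m$ such that $\Lt=\QQ(\mu_m)$ contains $L$ and $\Lt\otimes_LL'\cong\Lt^n$. Set $V=\Lt\otimes_LU$. Let $P$ be the group of those $u\in\Lt\otimes_LL'$ which satisfy $u^m=1$ and have norm $1$ in $\Lt$. Thus
\[
P=\{\,(u_1,\dots,u_n)\in\mu_m^n\mid u_1\cdots u_n=1\,\}.
\]
The group $\Delta=P\rtimes\Gal(\Lt/L)$ acts on $V$. A basis of $\Lt$ over $L$ identifies $V$ with a power of $U$, and $\Delta$ acts by matrices with entries in $L'$. So $V$ is a geometric representation.

Over an algebraic closure $\bar K$ of $K$ the space $V$ is a direct sum of lines $\ell_{j,\tau}$, indexed by $1\le j\le n$ and the embeddings $\tau\colon\Lt\to\bar K$. An element $u\in P$ acts on $\ell_{j,\tau}$ by $\tau(u_j)$. Suppose that $P$ acts trivially on a tensor product of $i$ such lines, where $i\le n$ is odd. The elements of $P$ with entries $\pm1$ show that all indices $j$ occur with multiplicities of the same parity. So $i=n$ and every $j$ occurs once. The elements with two entries $\zeta,\zeta^{-1}$, where $\zeta$ generates $\mu_m$, and all other entries $1$ then show that all the embeddings $\tau$ agree.

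Hence $V$ is admissible, and
\[
(\Alt^nV)^P\otimes_K\bar K=\bigoplus_\tau\ell_{1,\tau}\wedge\dots\wedge\ell_{n,\tau}.
\]
By \eqref{cm}~(2) the slope part containing $\ell_{j,\tau}$ depends only on $\tau$. Therefore $(\Alt^nV)^P\subset\bigoplus_\mu\Alt^nV_\mu$. The formula also shows that the natural map
\[
(\Alt^nV)^P\to\Alt^n_{\Lt}V=\Lt\otimes_L\Alt^n_LU
\]
is an isomorphism. It commutes with $F$ and with $\Gal(\Lt/L)$. Taking invariants we get $(\Alt^nV)^\Delta\cong\Alt^n_LU\cong N$.\qed

\section{Making the group action integral}

\seg\label{rigid}
\begin{claim}{Proposition}
Let $V$ be an admissible representation of $\Delta$ and let $D\subset V$ be any Dieudonn\'e lattice, not necessarily $\Delta$-stable. Then there are an abelian variety $B$ and a finite subgroup $\Gamma\subset\Aut(B)\wr\Sym_n$ such that $Y=B^n$ has the following properties.
\begin{enumerate}
\item $H^i(Y)^\Gamma=0$ for all odd $i<n$.
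\item $H^n(Y)^\Gamma$ is contained in the K\"unneth component $H^1(B)^{\otimes n}$.
\item $H^n(Y)^\Gamma$ is isomorphic to the crystal $(\Alt^nV)^\Delta\cap D^{\otimes n}$.
\end{enumerate}
\end{claim}

The proof occupies the rest of this section. It depends on a power $q$ of $p$, which will be chosen in \eqref{chooseq}.

\seg\label{big}
Let $S$ be the group of all permutations of the set $\Delta$. We embed $\Delta$ into $S$ by left multiplication. Let $\Vhat$ be the isocrystal of all functions $f\colon S\times\FF_q\to V$ such that
\[
f(\delta s,c)=\delta f(s,c)\quad(\delta\in\Delta),\qquad\sum_{c\in\FF_q}f(s,c)=0.
\]
Let $T$ be the additive group of functions $\theta\colon\Delta\backslash S\to\FF_q$. The finite group $G=T\rtimes(S\times\FF_q^\times)$ acts on $\Vhat$ by
\[
(\theta f)(s,c)=f(s,c+\theta(s)),\qquad((s',\alpha)f)(s,c)=f(ss',c\alpha).
\]
The space $\Vhat$ is a direct sum of copies of $V$, and $G$ acts by matrices with entries in $\QQ[\Delta]$. So $\Vhat$ is a geometric representation of $G$.

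For $a\in\Delta$ and $\theta\in T$ we define a morphism of isocrystals
\[
\ell_{a,\theta}\colon\Vhat\to V,\qquad f\mapsto\sum_{s\in\Delta\backslash S}s(a)^{-1}f(s,\theta(s)).
\]
Here $s(a)\in\Delta$ is the value of the permutation $s$ at $a$, so that each term depends only on the coset of $s$. The group $G$ permutes the maps $\ell_{a,\theta}$. Their common kernel is zero: varying $\theta$ at one coset shows that for $f$ in this kernel $f(s,c)$ does not depend on $c$. Hence
\[
\Dhat=\{\,f\in\Vhat\mid\ell_{a,\theta}(f)\in D\text{ for all }a,\theta\,\}
\]
is a $G$-stable Dieudonn\'e lattice. The $\ell_{a,\theta}$ embed it into a power of $D$ with torsion-free cokernel, so as a direct summand over $W$. Therefore
\begin{equation}\label{test}
\Dhat^{\otimes n}=\Bigl\{\,z\in\Vhat^{\otimes n}\Bigm|\Bigl(\bigotimes_{j=1}^n\ell_{a_j,\theta_j}\Bigr)(z)\in D^{\otimes n}\text{ for all }a_j,\theta_j\,\Bigr\}.
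\end{equation}

\seg\label{invariants}
Let $\Gamma_0\subset G^n$ be generated by the diagonal copy of $S\times\FF_q^\times$ and by $T_0=\{(\theta_j)\in T^n\mid\sum\theta_j=0\}$. Define $w\colon\FF_q\to\ZZ$ by $w(0)=1-q$ and $w(c)=1$ for $c\ne0$. Note that $\sum_cw(c)=0$.

We view elements of $\Vhat^{\otimes n}$ as functions on $(S\times\FF_q)^n$ with values in $V^{\otimes n}$. For $x\in(V^{\otimes n})^\Delta$ let $\psi(x)$ be the function given by
\[
\psi(x)(\delta_1s,c_1;\dots;\delta_ns,c_n)=w(c_1+\dots+c_n)\,(\delta_1\otimes\dots\otimes\delta_n)x,
\]
and by zero if the $n$ arguments in $S$ are not all in the same coset. It is well defined because $x$ is invariant.

\medskip\noindent
\begin{claim}{Lemma}
The map $\psi$ is an isomorphism of isocrystals from $(V^{\otimes n})^\Delta$ onto $(\Vhat^{\otimes n})^{\Gamma_0}$. It commutes with the permutations of the tensor factors.
\end{claim}

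\begin{proof}
All assertions except surjectivity are visible from the formula, so it suffices to compare dimensions. Over $\bar K$ the space $\Vhat$ is a direct sum of copies of $V$, indexed by the pairs consisting of a coset $\Delta s$ and a nontrivial additive character $\chi$ of $\FF_q$. On such a copy $T$ acts by the character $\theta\mapsto\chi(\theta(s))$. These characters of $T$ are pairwise distinct. Hence $(\Vhat^{\otimes n})^{T_0}$ is a direct sum of one copy of $V^{\otimes n}$ for each pair. The group $S\times\FF_q^\times$ permutes the pairs transitively. The stabilizer of a pair with $s=1$ is $\Delta$, and it acts diagonally on the corresponding copy of $V^{\otimes n}$. So both spaces have the same dimension.
\end{proof}

\seg\label{scalar}
\begin{claim}{Lemma}
For each $\mathbf a=(a_1,\dots,a_n)\in\Delta^n$ there is a rational number $\kappa_{\mathbf a}$, independent of $q$, with the following property. For all $\theta_1,\dots,\theta_n\in T$ there is $\xi\in\ZZ[\Delta^n]$ such that
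\[
\Bigl(\bigotimes_j\ell_{a_j,\theta_j}\Bigr)(\psi(x))=\kappa_{\mathbf a}x+q\,\xi x\qquad\text{for all }x\in(V^{\otimes n})^\Delta.
\]
The numbers $\kappa_{\mathbf a}$ are not all zero.
\end{claim}

\begin{proof}
The left hand side is
\[
\sum_{s}w\Bigl(\sum_j\theta_j(s)\Bigr)\bigl(s(a_1)^{-1}\otimes\dots\otimes s(a_n)^{-1}\bigr)x,
\]
where $s$ runs through representatives of $\Delta\backslash S$. As $w\equiv1$ modulo $q$, this equals $|\Delta|^{-1}\Sigma_{\mathbf a}x+q\xi x$ with $\xi\in\ZZ[\Delta^n]$ and
\[
\Sigma_{\mathbf a}=\sum_{s\in S}s(a_1)^{-1}\otimes\dots\otimes s(a_n)^{-1}.
\]

Since $S$ is the full symmetric group, $\Sigma_{\mathbf a}$ is an integral multiple of the sum of all $\delta_1\otimes\dots\otimes\delta_n$ for which $\delta_i=\delta_j$ holds exactly when $a_i=a_j$. For a partition $\pi$ of the set $\{1,\dots,n\}$ let $E_\pi$ be the sum of all $\delta_1\otimes\dots\otimes\delta_n$ for which $j\mapsto\delta_j$ is constant on the blocks of $\pi$. By inclusion and exclusion, $\Sigma_{\mathbf a}$ is an integral linear combination of the $E_\pi$.

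The operator $E_\pi$ is the tensor product over the blocks $I$ of the operators $\sum_\delta\delta^{\otimes I}$, whose image is $(V^{\otimes I})^\Delta$. If $\pi$ has more than one block, some block has odd size less than $n$. Then $E_\pi=0$ on $V^{\otimes n}$, because $V$ is admissible. If $\pi$ has one block, then $E_\pi x=|\Delta|x$. So $|\Delta|^{-1}\Sigma_{\mathbf a}$ acts on $(V^{\otimes n})^\Delta$ by a rational number $\kappa_{\mathbf a}$. For $a_1=\dots=a_n$ we get $\kappa_{\mathbf a}=|S|/|\Delta|$.
\end{proof}

\seg\label{chooseq}
Let $\kappa$ be one of the nonzero $\kappa_{\mathbf a}$ of least $p$-adic valuation. We now choose $q$ so large that
\[
q\kappa^{-1}(\delta_1\otimes\dots\otimes\delta_n)D^{\otimes n}\subset pD^{\otimes n}\qquad\text{for all }\delta_1,\dots,\delta_n\in\Delta.
\]

\noindent
\begin{claim}{Lemma}
For $x\in(V^{\otimes n})^\Delta$ we have $\psi(x)\in\Dhat^{\otimes n}$ if and only if $\kappa x\in D^{\otimes n}$.
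\end{claim}

\begin{proof}
By \eqref{test} and \eqref{scalar}, the first condition means that all the operators $\kappa_{\mathbf a}\kappa^{-1}+q\kappa^{-1}\xi$ which occur there map $\kappa x$ into $D^{\otimes n}$. Each of these operators preserves $D^{\otimes n}$. Those with $\kappa_{\mathbf a}=\kappa$ are congruent to the identity modulo $p$, and hence are automorphisms of $D^{\otimes n}$. This proves both implications.
\end{proof}

\seg
{\it Proof of \eqref{rigid}}.
By \eqref{abrep} there is an abelian variety $B$ with an action of $G$ such that $H^1(B)=\Dhat$. Let $\Gamma\subset\Aut(B)\wr\Sym_n$ be the finite group generated by the image of $\Gamma_0$, by $\Sym_n$, and by the tuples of signs $(\varepsilon_j)$ with $\prod\varepsilon_j=1$.

Such a tuple acts on $H^{i_1}(B)\otimes\dots\otimes H^{i_n}(B)$ by $\prod\varepsilon_j^{i_j}$. So this K\"unneth component has nonzero invariants only if all $i_j$ have the same parity. If $\sum i_j$ is odd and at most $n$, this forces $i_j=1$ for all $j$. This proves (1) and (2).

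On $H^1(B)^{\otimes n}$ the tuples of signs act trivially. The group $\Sym_n$ acts by permuting the factors, twisted by the sign character, because the classes have odd degree. By \eqref{invariants} and \eqref{chooseq} we obtain
\[
H^n(Y)^\Gamma=\Dhat^{\otimes n}\cap\psi\bigl((\Alt^nV)^\Delta\bigr)=\kappa^{-1}\psi\bigl((\Alt^nV)^\Delta\cap D^{\otimes n}\bigr).
\]
As $\kappa^{-1}\psi$ commutes with $F$, this proves (3).\qed

\section{Construction of the variety}

\seg\label{main}
\begin{claim}{Theorem}
Let $M$ be an $n$-symmetric crystal of level $n$. There is a smooth projective variety $X$ over $k$ of dimension $n+1$ such that $H^n(X)\cong M$ and $H^i(X)=0$ for all odd $i<n$.
\end{claim}

\medskip
Together with \eqref{necessary} this is the theorem of the introduction. The order of the group $\Gamma$ is divisible by $p$, so we have to show that its invariant classes descend integrally to a quotient.

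\seg\label{descent}
\begin{claim}{Lemma}
Let $Y=B^n$ and $\Gamma\subset\Aut(B)\wr\Sym_n$ satisfy \eqref{rigid}~(1) and (2). Then there is a smooth projective variety $X'$ of dimension at least $n+1$ with $H^n(X')\cong H^n(Y)^\Gamma$ and $H^i(X')=0$ for all odd $i<n$.
\end{claim}

\begin{proof}
By \cite{Se}, Prop.~15, there is a smooth complete intersection $Z$ of dimension $n+1$ in a projective space on which $\Gamma$ acts freely by linear transformations. For $i\le n$ the space $H^i(Z)[1/p]$ is zero if $i$ is odd, and is spanned by a power of the hyperplane class if $i$ is even. The quotient $X'=(Y\times Z)/\Gamma$ is smooth and projective. The K\"unneth formula and \eqref{rigid}~(1) give
\begin{equation}\label{rat}
H^i(X')[1/p]=H^i(Y)^\Gamma[1/p]\qquad\text{for odd }i\le n.
\end{equation}

Let $C$ be the total complex of global sections of the Godement resolution of the de Rham--Witt complex of $Y\times Z$. It computes $H^*_{\crys}(Y\times Z/W)$ (\cite{Il}, II.1 and II.2), and the endomorphisms of $Y\times Z$ act on it strictly functorially. By \'etale descent for the covering $Y\times Z\to X'$, the crystalline cohomology of $X'$ is the hypercohomology $H^*(\Gamma,C)$.

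Let $\pi_j$ be the endomorphism of $Y\times Z$ which replaces the $j$-th coordinate of $Y$ by zero. The $\pi_j$ are commuting idempotents, and conjugation by $\Gamma$ permutes them. Hence $e=\prod_j(1-\pi_j^*)$ is an idempotent endomorphism of $C$ which commutes with $\Gamma$. We obtain a decomposition
\[
H^n_{\crys}(X'/W)=H^n(\Gamma,eC)\oplus H^n(\Gamma,(1-e)C),
\]
compatible with Frobenius.

As the cohomology of $Y$ is free over $W$, the cohomology of $C$ is $H^*(Y)\otimes H^*_{\crys}(Z/W)$. On it, $e$ is the projection to the components which have positive degree in each of the $n$ factors $B$. So $eC$ has no cohomology in degrees less than $n$, and $H^n(eC)=H^1(B)^{\otimes n}$. By \eqref{rigid}~(2) it follows that
\[
H^n(\Gamma,eC)=(H^1(B)^{\otimes n})^\Gamma=H^n(Y)^\Gamma .
\]
This is a free $W$-module, and by \eqref{rat} the other summand is torsion.
\end{proof}

\seg
{\it Proof of \eqref{main}}.
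We apply \eqref{rational} to $N=M[1/p]$. This gives an admissible representation $V$ of a finite group $\Delta$ with $N=(\Alt^nV)^\Delta\subset\bigoplus_\mu\Alt^nV_\mu$. Choose $t$ and $D\subset V^t$ as in \eqref{lattice}. By \eqref{admissible} the representation $V^t$ of $\Delta\wr\Sym_t$ is admissible, and by \eqref{wreath} we have
\[
\bigl(\Alt^n(V^t)\bigr)^{\Delta\wr\Sym_t}\cap D^{\otimes n}=\diag(M)\cong M.
\]
Now \eqref{rigid} and \eqref{descent} give a smooth projective variety $X'$ of dimension at least $n+1$ with the required cohomology.

By Berthelot's weak Lefschetz theorem \cite{Be}, restriction from a smooth projective variety of dimension $d$ to a smooth hypersurface section of sufficiently large degree is an isomorphism on integral crystalline cohomology in degrees less than $d-1$. We take such sections of $X'$ until the dimension is $n+1$.\qed

\seg
The Hodge slopes of a crystal are the exponents of the elementary divisors of $F$. They lie in $[0,n]$ if and only if the crystal is of level $n$.

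\medskip\noindent
\begin{claim}{Corollary}
Let $N$ be an isocrystal with slopes $\lambda_1\le\dots\le\lambda_h$, and let $\mu_1\le\dots\le\mu_h$ be integers. The following are equivalent.
\begin{enumerate}
\item There is a smooth projective variety $X$ such that $H^n(X)$ has Newton slopes $\lambda_i$ and Hodge slopes $\mu_i$.
\item $N$ is $n$-symmetric, all $\mu_i$ lie in $[0,n]$, and $\sum_{i\le j}\mu_i\le\sum_{i\le j}\lambda_i$ for all $j$, with equality for $j=h$.
\end{enumerate}
\end{claim}

\begin{proof}
That (1) implies (2) follows from \eqref{necessary} and Mazur's inequality. If the inequalities in (2) hold, then $N$ contains a lattice with Hodge slopes $\mu_i$ by \cite{KR}, Theorem~A. (That theorem is stated over $\bar\FF_p$, over which $N$ is defined.) We apply \eqref{main} to this lattice.
\end{proof}

\seg
For example, there is a smooth projective fourfold $X$ such that $H^3(X)$ has Newton slopes $(0,\frac32,\frac32,\frac32,\frac32,3)$ and Hodge slopes $(0,0,2,2,2,3)$. This crystal is not isomorphic to its dual $H^3(X)^*$, so by Poincar\'e duality it is not the third cohomology of a threefold. Because of the slope $3$ it does not occur in smaller dimension either. Thus the dimension $n+1$ in \eqref{main} cannot be lowered in general.

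\end{document}
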